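\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title[Warped product Ricci flow in higher genus]{Long-time asymptotics of warped product Ricci flows over surfaces of higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the long-time behavior of Ricci flows of warped products $M\times S^1$, where $M$ is a closed surface of genus at least two. The diameter is asymptotic to a constant times $\sqrt t$, $\sqrt t\,\log\log t$ or $\sqrt t\,\log t$. In the last two cases a family of tori pinches, at explicit rates, and the flow rescales to a metric graph. We determine exactly which limits and rates occur.
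\end{abstract}

\maketitle

\section{Introduction}

The collapsing regions of a three-dimensional Ricci flow are less well understood than the hyperbolic ones, and flows with symmetry are a natural place to look for precise answers. We first recall what is known.

Lott described the immortal flows on closed three-manifolds that have curvature $O(t^{-1})$ and diameter $O(\sqrt t)$ \cite{L10}. Bamler showed that the curvature bound always holds \cite{Bam}. Recently Lott proved the diameter bound on manifolds of type $\R^3$, Nil and Sol \cite{L26}. That paper discusses whether the bound holds on every manifold that admits a locally homogeneous metric, and names $H^2\times\R$ and $\widetilde{\mathrm{SL}(2,\R)}$ as the remaining cases.

Lott and Sesum \cite{LS} studied warped products $h=g+e^{2u}d\theta^2$ on $N=M\times S^1$, with $M$ a closed connected orientable surface. After an isotopy of $M$, the Ricci flow becomes
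\begin{equation}\label{flow}
\partial_tg=-Rg+2\,du\otimes du,\qquad \partial_tu=\Delta u,
\end{equation}
which is the flow of List \cite{Li}. When $\chi(M)\ge0$ they found the limiting behavior. When $\chi(M)<0$ they proved that the flow is immortal with curvature $O(t^{-1})$, and that on the thick part of $g(t)/t$ the scalar curvature tends to $-1$ and the gradient of $u$ tends to zero \cite[Theorem 1.1(ii),(iv)]{LS}. They left open whether the diameter is $O(\sqrt t)$, or whether a closed geodesic can pinch \cite[Remark 2.20]{LS}.

This paper gives a classification in the case $\chi(M)<0$, which we assume from now on. A surface is called hyperbolic if its scalar curvature is $-1$. An \emph{asymptotic datum} consists of the following.
\begin{enumerate}
\item A possibly empty family $\Gamma$ of disjoint, noncontractible, pairwise nonisotopic simple closed curves. Its dual graph $\cG$ has a vertex $v$ for each component $M_v$ of $M-\Gamma$, and an edge $e=vw$ for each curve.
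\item A complete finite-area hyperbolic metric $\gamma_v$ on each $M_v$, up to isotopy.
\item A real number $b_v$ for each vertex. For $e=vw$ put $J_e=|b_v-b_w|$. The edge is \emph{fast} if $J_e>0$ and \emph{slow} if $J_e=0$.
\item An orientation of the slow edges with no directed cycle. In particular, no edge of $\cG$ is a loop.
\end{enumerate}
Put $A_v=|\chi(M_v)|$. For $y=(y_v)$ and a slow edge $e$ directed from $w$ to $v$, put $j_e(y)=y_v-y_w$. Let $y^*$ be the unique solution of the problem
\begin{equation}\label{QP}
\text{minimize }|y|^2=\sum_vA_vy_v^2\quad\text{subject to }j_e(y)\ge1\text{ for all slow }e.
\end{equation}

\begin{thm}\label{main}
For every solution of (\ref{flow}) there are an asymptotic datum and points $p_v\in M$ such that the following hold as $t\to\infty$.
\begin{enumerate}
\item[(i)] Based at $p_v$, the triple $(M,g(t)/t,u(t))$ converges smoothly to $(M_v,\gamma_v,b_v)$.
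\item[(ii)] $\displaystyle u(p_v,t)=b_v+\frac{2\pi y_v^*+o(1)}{\sqrt{\log t}}$.
\item[(iii)] The least $g(t)$-length $L_e(t)$ of a curve homotopic to $e\in\Gamma$ satisfies
\[
L_e(t)=\begin{cases}
t^{\frac{\pi}{2\sqrt{\pi^2+J_e^2}}+o(1)}&\text{if $e$ is fast},\\[2pt]
\sqrt t\,(\log t)^{-j_e(y^*)^2+o(1)}&\text{if $e$ is slow}.
\end{cases}
\]
\end{enumerate}
\end{thm}

\begin{thm}\label{real}
Every asymptotic datum arises from some solution of (\ref{flow}).
\end{thm}

\begin{cor}\label{tri}
Every warped product Ricci flow on $N$ is of exactly one of three types, and each type occurs in every genus at least two.
\begin{enumerate}
\item[(I)] $\Gamma=\emptyset$. Then $g(t)/t$ converges smoothly to a hyperbolic metric on $M$ and $u$ converges to a constant, both at a rate $t^{-c}$.
\item[(II)] $\Gamma\ne\emptyset$ and all $b_v$ are equal. Then $tR\to-1$ and $t|\nabla u|^2\to0$ uniformly on $M$, and $\sqrt{\log t}\,\osc u\to2\pi(\max y^*-\min y^*)$. In the Gromov--Hausdorff sense, $\big(N,\frac{h(t)}{t(\log\log t)^2}\big)$ converges to $\cG$ with edge lengths $2\sqrt2\,j_e(y^*)^2$.
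\item[(III)] The $b_v$ are not all equal. Then $\big(N,\frac{h(t)}{t(\log t)^2}\big)$ converges to $\cG$ with edge lengths $\sqrt2\big(1-\pi/\sqrt{\pi^2+J_e^2}\big)$, the slow edges being contracted.
\end{enumerate}
Thus $\diam(N,h(t))$ is asymptotic to a positive multiple of $\sqrt t$, $\sqrt t\log\log t$ or $\sqrt t\log t$, respectively. Types (I) and (III) are open in the $C^\infty$-topology on warped product initial metrics, so every path from one to the other meets type (II).
\end{cor}

\begin{remark}
In type (II), the conclusions of \cite[Theorem 1.1(iv)]{LS} hold on all of $M$, and yet the diameter is not $O(\sqrt t)$. The slow exponents are squares of rational numbers and depend only on combinatorial data. In genus two, every flow of type (II) has
\[
\diam(N,h(t))\sim2\sqrt2\,\sqrt t\,\log\log t,\qquad \osc u\sim2\pi/\sqrt{\log t}.
\]
If $\cG$ is a triangle of slow edges and the $A_v$ are equal, then the exponents are $1,1,4$.
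\end{remark}

\begin{remark}
We compare $g$ with the hyperbolic metric in its conformal class. This decomposition was used for harmonic Ricci flow on finite time intervals by Buzano and Rupflin \cite{BR}; see \cite{RTZ} for degenerating collars in a related flow. The energy decay comes from an inequality of \L ojasiewicz type, in the spirit of \cite{Si}, that is uniform over moduli space. The slow edges are governed by an ODE on $\cG$, of which the flow is an asymptotic pseudotrajectory in the sense of \cite{Be}. Theorem \ref{real} is proved by a linking argument, as in critical point theory \cite{Ra}.
\end{remark}

\begin{remark}
We do not treat metrics that are not warped products, and we do not know whether type (II) is nowhere dense.
\end{remark}

Section \ref{s2} contains the a priori estimates, and Section \ref{s3} the analysis of the collars. The results above are proved in Section \ref{s4}.

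\section{A priori estimates}\label{s2}

Subsections \ref{ss21} and \ref{ss22} set up the normalized flow and its conformal geometry. In Subsections \ref{ss23} and \ref{ss24} we bound the conformal factor and the energy. Subsection \ref{ss25} deals with the thick part.

\subsection{The normalized flow}\label{ss21}

From now on $g$ denotes $g(t)/t$, and $\tau=\log t$. Then
\begin{equation}\label{nf}
\partial_\tau g=-(R+1)g+2\,du\otimes du,\qquad \Box u=0,
\end{equation}
where $\Box=\partial_\tau-\Delta$. Put $P=R+1-|\nabla u|^2$ and
\[
W=\int_M(R+1)\,dV,\quad E=\int_M|\nabla u|^2dV,\quad D=\int_M\big(|\nabla u|^4+2(\Delta u)^2\big)dV.
\]
Equations (2.15), (2.16), (2.22) and (2.31) of \cite{LS} become
\begin{equation}\label{ev}
\begin{gathered}
\Box|\nabla u|^2=-2|\nabla^2u|^2+|\nabla u|^2(1-2|\nabla u|^2),\\
\Box P=P(P-1)+|\nabla u|^4+2(\Delta u)^2,\\
\partial_\tau dV=-P\,dV,\qquad W'=E-W,\qquad E'=-D.
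\end{gathered}
\end{equation}
The condition $P\ge0$ is preserved, and it implies $E\le W$.

\begin{lem}\label{gap}
If $|u|\le K$ and $|\nabla u|^2\le\frac12-\delta_0$ at one time, then $|\nabla u|^2\le\frac12-\delta$ at all later times, with $\delta=\delta(K,\delta_0)>0$.
\end{lem}
\begin{proof}
The bound $|u|\le K$ persists. Put $f=|\nabla u|^2+\delta_0e^{2(u-K)}$. By (\ref{ev}), $\Box f\le|\nabla u|^2(1-2f)$. Hence $f\le\frac12$ persists.
\end{proof}

A flow that starts at $t=0$ has $P\ge0$, has $|\nabla u|^2<\frac12$ at $\tau=0$, and has $W\to0$ \cite[(2.19), (2.20), Corollary 2.3]{LS}. The curvature bound of \cite{LS} bounds $R$ and $\nabla^2u$. By Lemma \ref{gap} and Shi's estimates \cite{Shi} for $h$, there are $\delta\in(0,\frac14]$ and constants $K_k$ such that for $\tau\ge0$,
\begin{equation}\label{B}
P\ge0,\qquad|\nabla u|^2\le\tfrac12-\delta,\qquad|\nabla^kR|+|\nabla^ku|\le K_k\quad(k\ge0).
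\end{equation}

We will often use the following form of the maximum principle. On a complete ancient solution with bounded geometry,
\begin{equation}\label{MP}
\text{a bounded $f$ with $\Box f\le-cf$, $c>0$, is nonpositive.}
\end{equation}

\subsection{The conformal class}\label{ss22}

Write $g=e^{2\phi}\gamma$ with $\gamma$ hyperbolic, and put $\Phi=\max_M\phi$. Then $2\Delta\phi=-R-e^{-2\phi}$. Since $R\ge-1$, we have $\phi\ge0$. At a maximum of $\phi$ we have $R\ge-e^{-2\Phi}$. Also $W=\int(e^{2\phi}-1)\,dV_\gamma$.

Let $\lambda(p)$ and $\lambda_\gamma(p)$ be the least lengths, for $g$ and $\gamma$, of a noncontractible loop at $p$. The function $\log\lambda_\gamma$ is uniformly Lipschitz.

Consider a closed $\gamma$-geodesic of length $\ell$. On the corresponding annular cover $\cA$,
\begin{equation}\label{cyl}
\begin{gathered}
\gamma=dr^2+\rho^2d\psi^2=\rho^2(dz^2+d\psi^2),\qquad\psi\in\R/\Z,\quad0<z<m,\\
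m=\frac{\sqrt2\pi}{\ell},\qquad\rho=\ell\cosh\frac r{\sqrt2}=\frac{\ell}{\sin(\pi z/m)}.
\end{gathered}
\end{equation}
We use the collar theorem \cite[Chapter 4]{Bu} in the following form. There is a $z_*$ such that for $z_0\ge z_*$, the \emph{collars} $\{z_0\le z\le m-z_0\}$ of the primitive geodesics with $m>2z_0$ embed disjointly in $M$. There are boundedly many of them. The components of the complement have diameter bounded above, and injectivity radius bounded below, in terms of $z_0$ and the genus. By (\ref{cyl}), a collar has $\rho\le C/z_0$ and area at most $C/z_0$.

The next lemma is Gardiner's formula \cite{Ga}, together with a version of Wolpert's gradient estimate \cite{Wo}. Let $u_1,u_2$ be the components of $\nabla u$ along the $g$-unit vectors in the directions $\partial_z,\partial_\psi$.

\begin{lem}\label{len}
We have
\begin{equation}\label{gard}
(\log\ell)'=-\frac1m\int_\cA(u_1^2-u_2^2)\,dz\,d\psi.
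\end{equation}
In particular $|(\log\ell)'|\le\max|\nabla u|^2$. There is an $\ell_0>0$ such that $|\ell'|\le E$ for every simple closed geodesic with $\ell\le\ell_0$.
\end{lem}
\begin{proof}
The number $1/m$ is the least Dirichlet energy of a function on $\cA$ with boundary values $0$ and $1$, and $z/m$ is the minimizer. Differentiating its energy by (\ref{nf}) gives (\ref{gard}).

Let $f=\sech^2(r/\sqrt2)$, and let $\Sigma$ be its sum over the fibers of $\cA\to M$. The sum converges in $C^2$, since $f$ is integrable and its derivatives are bounded by multiples of $f$. We have $\Delta_\gamma f=f-2f^2$. This is at least $f/2$ where $f\le\frac14$, and at least $(f-3)/2$ everywhere. For small $\ell$ the set $\{f>\frac14\}$ embeds in $M$. So $\Delta_\gamma\Sigma\ge(\Sigma-3)/2$, and $\Sigma\le3$. As $dz\,d\psi=\ell^{-2}f\,dV_\gamma$ and $dV_\gamma\le dV$, equation (\ref{gard}) gives $|\ell'|\le3E/(\sqrt2\pi)\le E$.
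\end{proof}

\subsection{The conformal factor}\label{ss23}

\begin{lem}\label{record}
Given the constants in (\ref{B}), for every sufficiently small $\beta>0$ there is a $W_0>0$ with the following property. If (\ref{B}) holds on $[\tau-\beta,\tau]$, $W(\tau)\le W_0$ and $e^{-2\Phi(\tau)}\le\delta$, then $\Phi(\tau)<\Phi(\tau-\beta)$.
\end{lem}
\begin{proof}
Let $p$ be a maximum point of $\phi(\cdot,\tau)$, so that $R(p,\tau)\ge-\delta$. As $\partial_\tau R$ is bounded, for small $\beta$ we have $R(p,\cdot)\ge-\frac32\delta$ on $[\tau-\beta,\tau]$. Fix such a $\beta$. In this proof $o(1)$ refers to $W_0\to0$.

The function $R+1\ge0$ is uniformly Lipschitz, is at least $\frac34$ at $p$, and has integral $W$. So a ball of definite radius around $p$ has area $o(1)$, and there is a simple geodesic loop at $p$ of length $o(1)$. If it bounded a disk, the Gauss--Bonnet theorem would give $W\ge2\pi$. Hence $\lambda(p,\cdot)=o(1)$ on $[\tau-\beta,\tau]$.

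Take a shortest noncontractible loop at $p$ at time $\tau-\beta$, parametrized by arclength. Throughout $[\tau-\beta,\tau]$, the second derivative of $u$ along it is bounded. By Rolle's theorem the first derivative is $o(1)$. Computing the change of its length from (\ref{nf}) gives
\begin{equation}\label{r1}
\lambda(p,\tau)\le e^{-\beta(\frac12-\frac34\delta)+o(1)}\,e^{\Phi(\tau-\beta)}\lambda_\gamma(p,\tau-\beta).
\end{equation}
At time $\tau$, the function $\Phi-\phi\ge0$ vanishes at $p$ and has bounded Laplacian. Pull it back by $\exp_p$. The Harnack inequality and the gradient estimate show that it is $o(1)$ on $B(p,\lambda(p,\tau))$. Therefore
\begin{equation}\label{r2}
\lambda(p,\tau)\ge e^{\Phi(\tau)-o(1)}\lambda_\gamma(p,\tau).
\end{equation}

Lift $p$ to the annular cover defined by a shortest noncontractible $\gamma(\tau)$-loop at $p$. Since $\log\rho$ is Lipschitz, $\rho(p,\tau)=(1+o(1))\lambda_\gamma(p,\tau)$. Put $m_-=z(p)$ and $m_+=m-z(p)$. Then
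\[
\frac1{\rho(p)}=\frac{m_-+m_+}{\sqrt2\pi}\,\sin\frac{\pi m_-}{m_-+m_+}.
\]
The right-hand side is homogeneous of degree one, increasing in each variable, and at most $\min m_\pm$. In particular $m_\pm(\tau)\to\infty$.

By (\ref{nf}), the identity map between the two times is $K$-quasiconformal with $K=e^{\beta(\frac12-\delta)}$. So the two sides of the time-$\tau$ circle through $p$ have moduli at least $m_\pm(\tau)/K$ at time $\tau-\beta$. By Teichm\"uller's module theorem, an essential annulus in $\R\times\R/\Z$ contains a straight annulus whose modulus is smaller by at most a universal constant; see \cite[Theorem 2.1]{Mc}. The two straight annuli so obtained lie on opposite sides of $p$. Hence $m_\pm(\tau-\beta)\ge m_\pm(\tau)/K-C$, and
\[
\lambda_\gamma(p,\tau-\beta)\le\rho(p,\tau-\beta)\le e^{\beta(\frac12-\delta)+o(1)}\lambda_\gamma(p,\tau).
\]
With (\ref{r1}) and (\ref{r2}), this gives $\Phi(\tau)\le\Phi(\tau-\beta)-\frac14\beta\delta+o(1)$.
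\end{proof}

\subsection{Energy decay}\label{ss24}

\begin{lem}\label{loj}
If $0\le\phi\le\Lambda$ and $E\le\Lambda$, then $D\ge cE^{3/2}$, where $c>0$ depends only on $\Lambda$ and the genus.
\end{lem}
\begin{proof}
Assume $E>0$ and put $z_1=z_*+E^{-1/2}$. Let $M'$ be the union of the collars with parameter $z_1$. It has area at most $C/z_1$, so
\[
\int_{M'}|\nabla u|^2\,dV\le CE^{1/4}D^{1/2}.
\]
The set $M-M'$ is covered by boundedly many pieces of two kinds. The first are the components of the complement of the collars with parameter $z_*$. There $\osc u\le CD^{1/4}$ by Morrey's inequality. The second are cylinders of flat length at most $2z_1$. There the averages of $u$ over the circles vary by at most $\sqrt{2z_1E}$. By Morrey's inequality in the flat metric, $u$ is within $CD^{1/4}$ of these averages. So $u(M-M')$ lies in a finite union $I$ of intervals with $|I|\le C(E^{1/4}+D^{1/4})$.

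If $f$ is a primitive of $1_I$ with $0\le f\le|I|$, then
\[
\int_{M-M'}|\nabla u|^2\,dV\le-\int_Mf(u)\Delta u\,dV\le C|I|D^{1/2}.
\]
Thus $E\le C(E^{1/4}D^{1/2}+D^{3/4})$, which implies the lemma.
\end{proof}

We call a solution on $[T,\infty)$, $T\ge1$, \emph{controlled} if it satisfies (\ref{B}) and $\phi\le\Lambda$, and if $W(T)\le\Lambda T^{-2}$. Unless a single flow has been fixed, constants and $o(1)$ terms will be uniform over all solutions with the same control constants $\delta,K_k,\Lambda$. By (\ref{ev}) and Lemma \ref{loj}, $(E^{-1/2})'\ge c$. It follows that
\begin{equation}\label{dec}
E\le W\le C\tau^{-2},\qquad\int_\tau^{3\tau}\|\Delta u\|_{L^2}\le C\tau^{-1/2}.
\end{equation}

\begin{prop}\label{ctrl}
(a) Every solution of (\ref{flow}) is controlled on $[1,\infty)$.

(b) Fix $\delta,K_k,\Lambda$ and $\beta_1>0$. Suppose that a solution on $[T,\infty)$ satisfies (\ref{B}) and $\phi\le\Lambda$ on $[T,T+\beta_1]$, and that $W(T)\le\Lambda T^{-2}$. If $T$ is large in terms of the fixed constants, then the solution is controlled, with constants that depend only on the fixed ones.
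\end{prop}
\begin{proof}
(a) Since $W\to0$, Lemma \ref{record} shows that $\Phi$ cannot reach a large value for the first time at a late time. So $\Phi$ is bounded.

(b) After decreasing $\delta$, the first two conditions in (\ref{B}) and the bound on $u$ hold for all time. Let $T'\le\infty$ be the first time at which $\Phi$ equals $\Phi_1=1+\max(\Lambda,\frac12\log\frac1\delta)$.

We claim that $|R|+|\nabla^2u|$ is uniformly bounded on $[T,T')$. If not, take a sequence of solutions and the first times at which its maximum reaches $i$, and rescale parabolically by $i$ at a maximum point. The universal covers are uniformly bi-Lipschitz to rescaled hyperbolic planes, so they do not collapse, and we can pass to a limit. In the limit $u$ is constant, because $|\nabla u|^2\le\frac12$ before rescaling. We obtain a complete nonflat ancient Ricci flow of bounded nonnegative curvature whose time slices are uniformly bi-Lipschitz to $\R^2$. This is impossible, since the only oriented two-dimensional $\kappa$-solution is the round sphere \cite[Corollary 40.1]{KL}.

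Shi's estimates now give (\ref{B}) on $[T,T')$, and $W\le W(T)\le\Lambda T^{-2}$. If $T$ is large and $T'<\infty$, then Lemma \ref{record} at time $T'$ is a contradiction.
\end{proof}

\subsection{The thick part}\label{ss25}

For controlled solutions, all derivatives of $\phi$ are bounded, by elliptic estimates. The universal covers have bounded curvature and are uniformly bi-Lipschitz to the hyperbolic plane. So any sequence of lifted, time-translated, pointed solutions has a smoothly convergent subsequence. We refer to the result as a \emph{limit}.

\begin{lem}\label{liou}
An ancient limit with constant $u$ has $\phi=0$, and is the static hyperbolic plane.
\end{lem}
\begin{proof}
The conformal class, and hence $\gamma$, is constant in time. So $\Box\phi=\frac12(e^{-2\phi}-1)\le-c\phi$. Apply (\ref{MP}).
\end{proof}

The tensors $R+1$ and $du\otimes du$ have $L^1$-norm $O(\tau^{-2})$ and bounded derivatives. By interpolation, on $\{\lambda\ge\eta\}$ we have
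\begin{equation}\label{thick}
|\nabla^k\partial_\tau g|\le C_{k,\eta}\tau^{-3/2},\qquad|\nabla u|\le C_\eta\tau^{-3/4}.
\end{equation}
Similarly $\phi\to0$ smoothly there. A shortest loop at a point of $\{\lambda\ge\eta\}$ has bounded length and lies in $\{\lambda\ge c\eta\}$. Hence $|\partial_\tau\log\lambda|\le C_\eta\tau^{-3/2}$ at such a point, and
\begin{equation}\label{pers}
\lambda(p,\tau_1)\ge\eta\ \Longrightarrow\ \lambda(p,\tau_2)\ge\eta/2\qquad\text{for all }\tau_1,\tau_2\ge\tau(\eta).
\end{equation}

Given a family $\Gamma$ of curves, let $\ell_e$ and $m_e$ be the length and modulus of the $\gamma(\tau)$-geodesic in the class $e$. Let $M_v(\tau)$ be the components of the complement of these geodesics. A controlled solution with base points $p_v$ is \emph{pinched along $\Gamma$ at time $\tau$} if
\begin{itemize}
\item $\ell_e\le C/\tau$ for $e\in\Gamma$,
\item all other simple closed geodesics have length at least $c$, and
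\item $p_v\in M_v(\tau)$ and $\lambda(p_v)\ge c$.
\end{itemize}
Our estimates may also depend on these constants. By Lemma \ref{len}, (\ref{dec}) and (\ref{pers}), pinching at a large time $\tau$ implies pinching on $[\tau,3\tau]$ with weaker constants. Moreover $\ell_e\le C/\tau$ at all later times, and the last two conditions hold at all later times with $c/2$.

Put $u_v(\tau)=u(p_v,\tau)$. For a pinched solution, the collar theorem and (\ref{thick}) give
\begin{equation}\label{osc}
|u-u_v|\le C_\eta\tau^{-3/4}\quad\text{on }M_v(\tau)\cap\{\lambda\ge\eta\}.
\end{equation}

\begin{prop}\label{Gam}
For every solution of (\ref{flow}) there is a $\Gamma$ along which it is pinched at all large times. Based at $p_v$, the metrics $g(\tau)$ converge smoothly to a complete finite-area hyperbolic metric on $M_v$.
\end{prop}
\begin{proof}
For each simple closed curve, the derivative of $\min(\ell,\ell_0)$ is bounded by $E\le C\tau^{-2}$. So these functions converge, and all but finitely many of them stay above $\ell_0/2$ at large times. Let $\Gamma$ consist of the curves with limit zero. They are disjoint by the collar theorem, and $\ell_e\le\int_\tau^\infty E\le C/\tau$. Choose the $p_v$ outside the collars at a late time and use (\ref{pers}).

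Balls of fixed radius around $p_v$ are uniformly thick. On them $g(\tau)$ is smoothly Cauchy by (\ref{thick}), and $\phi\to0$. The limit is therefore that of a family of hyperbolic surfaces pinched along $\Gamma$, and is a complete finite-area metric on $M_v$.
\end{proof}

\section{Collars}\label{s3}

In this section the solutions are pinched along $\Gamma$ at the times under consideration. In Subsection \ref{ss31} we construct barriers, and in Subsection \ref{ss32} we compute the flux of $u$ through the collars. The last two subsections give the rates of pinching.

\subsection{Barriers}\label{ss31}

On the lift of the collar of $e$, put $a(p,\tau)=\log d_{g(\tau)}(p,ep)$, where $e$ acts as a deck transformation. This function descends to the collar, and $e^a$ is comparable to $\rho$.

Consider a limit based at collar points where $\rho$ takes values $\rho_i\to0$. The fields $\partial_\psi/\rho_i$, taken at the base times, subconverge to a nowhere vanishing field $X$. Powers of $e$ converge to the flow of $X$, so $X$ preserves the limiting $g$ and $u$ at all times. The vectors $\exp_p^{-1}(ep)/\rho_i$ converge smoothly to $X$, and so $a-\log\rho_i$ converges smoothly to $\log|X|$. We denote this limit also by $a$. The limit metric has the form
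\begin{equation}\label{sym}
g=ds^2+e^{2a}d\psi^2,\qquad X=\partial_\psi.
\end{equation}
There $\Delta a=-R/2$ and $\partial_\tau a=-(R+1)/2$, so $\Box a=-\frac12$.

By compactness, we can therefore fix the collar parameter $z_0$ so large that $a$ is smooth on the collars, with $|\nabla a|\le C$ and $\Box a\le-\frac12+\frac\delta4$. Put $\mu=(1-\delta)/2$. For a fixed small $\epsilon\in(0,1)$ we then have $\Box e^{-\epsilon a}\ge\epsilon\mu\,e^{-\epsilon a}$. Since $(\log\ell_e)'\ge-\mu$, the functions
\begin{equation}\label{bar}
B=(\ell_ee^{-a})^\epsilon\qquad\text{and}\qquad\big(e^{-\mu(\tau-\tau_0)}e^{-a}\big)^\epsilon
\end{equation}
are supersolutions of the heat equation. The first is comparable to $\sech^\epsilon(r/\sqrt2)$. The second is bounded below at time $\tau_0$. The maximum principle and (\ref{osc}) give the following.

\begin{lem}\label{mp}
Let $e=vw$, let $b$ be a bounded constant, and let $\omega$ be the supremum of $|u-b|$ on the geodesic $e$ during $[\tau_0,\tau]$. At time $\tau$, on the half of the collar adjacent to $M_v$,
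\[
|u-b|\le\sup_{[\tau_0,\tau]}|u_v-b|+C\omega B+C\tau_0^{-3/4}+C\left(\frac{e^{-\mu(\tau-\tau_0)}}{\ell_e(\tau)}\right)^\epsilon.
\]
On the whole collar, the same bound holds without the term $C\omega B$ if the supremum is taken over both $u_v$ and $u_w$. \qed
\end{lem}

\subsection{Flux}\label{ss32}

\begin{prop}\label{flux}
For $e=vw$ we have $\ell_e(u_v-u_w)^2\le C\tau^{-2}$. For $\tau_1\le\tau_2\le3\tau_1$,
\begin{equation}\label{fl}
4\pi A_v\big(u_v(\tau_2)-u_v(\tau_1)\big)=-\int_{\tau_1}^{\tau_2}\sum_{e=vw}\frac{u_v-u_w}{m_e}\,d\tau+o(\tau_1^{-1/2}).
\end{equation}
The integrand is $O(\tau^{-3/2})$.
\end{prop}
\begin{proof}
By (\ref{osc}), the averages of $u$ over the two boundary circles of the collar differ by $u_v-u_w+O(\tau^{-3/4})$. The square of this difference is at most $m_eE$. This gives the first assertion, and the last follows from it because $\ell_e\le C/\tau$.

Off the collars, let $\chi_v$ be the characteristic function of $M_v(\tau)$. Extend it to be affine in $z$ on each collar. Integration by parts and conformal invariance give
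\[
\int_M\chi_v\Delta u\,dV=-\sum_{e=vw}\frac{u_v-u_w}{m_e}+O(\tau^{-7/4}).
\]
Let $\Omega$ be the fixed set $M_v(\tau_1)\cap\{\lambda(\cdot,\tau_1)\ge\eta\}$. By (\ref{pers}), throughout $[\tau_1,\tau_2]$ it lies between $M_v(\tau)\cap\{\lambda\ge2\eta\}$ and $M_v(\tau)\cap\{\lambda\ge\eta/2\}$. So its area is $4\pi A_v+O(\eta)+o(1)$, and $\|\chi_v-1_\Omega\|_{L^2}^2\le C\eta+o(1)$. By (\ref{ev}),
\[
\frac d{d\tau}\int_\Omega(u-u_v(\tau_1))\,dV=\int_M\chi_v\Delta u\,dV+\int_M(1_\Omega-\chi_v)\Delta u\,dV+O(W).
\]
Integrate in time, using (\ref{dec}) and (\ref{osc}). This yields (\ref{fl}) with error $(C\sqrt\eta+o(1))\tau_1^{-1/2}$. Since $\eta$ is arbitrary, the proposition follows.
\end{proof}

For a single flow, with $\Gamma$ as in Proposition \ref{Gam}, we can sum (\ref{fl}) over the intervals $[3^k\tau,3^{k+1}\tau]$. We obtain constants $b_v$ with
\begin{equation}\label{bv}
u_v=b_v+O(\tau^{-1/2}).
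\end{equation}
This proves Theorem \ref{main}(i). Now apply Lemma \ref{mp} with $\tau_0=\delta\tau$. We have $\ell_e\ge ce^{-(\frac12-\delta)\tau}$ and $\mu(1-\delta)>\frac12-\delta$. So on each half collar,
\begin{equation}\label{tail}
|u-b_v|\le CB+o(1).
\end{equation}

\begin{lem}\label{far}
Fix a flow. Then $\phi\to0$ smoothly as $\tau$ and the distance to the geodesics of $\Gamma$ both tend to infinity.
\end{lem}
\begin{proof}
A point is at bounded distance from the geodesic $e$ if and only if it lies on a loop in the class $e$ of length $O(\ell_e)$. This condition persists over bounded time intervals, in both directions. So by (\ref{osc}) and (\ref{tail}), a limit based at points as in the lemma has constant $u$. Apply Lemma \ref{liou}.
\end{proof}

\subsection{The exponential rate}\label{ss33}

\begin{prop}\label{fast}
Fix a flow. For every $e\in\Gamma$, fast or slow,
\[
\lim_{\tau\to\infty}(\log\ell_e)'=-\frac12\Big(1-\frac\pi{\sqrt{\pi^2+J_e^2}}\Big).
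\]
\end{prop}
\begin{proof}
Let $\mathcal S$ be the set of limits based on the geodesic $e$ at times tending to infinity. They are eternal and have the form (\ref{sym}). The set $\mathcal S$ is compact, and is invariant under time translation if we keep the base point at $r=0$. The barrier $B$ passes to each limit, and $|u-b_\pm|\le CB$ for $\pm r\ge0$, where $|b_+-b_-|=J_e$. Here and below the bounds are uniform over $\mathcal S$.

Put $Z=(Z_1,Z_2)=\sqrt2\,(a_s,u_s)$ and $\nu=1-|Z|^2$. By Lemma \ref{far} and (\ref{cyl}), $Z\to(\pm1,0)$ uniformly as $r\to\pm\infty$. Pull back by the flow of $-\nabla a$, as in \cite[(3.7)]{LS}. Then $\Box=\partial_\tau-\partial_s^2$ on invariant functions. From (\ref{nf}) and $R=-2(a_{ss}+a_s^2)$ we get
\begin{equation}\label{Zeq}
\partial_\tau\,ds=-\tfrac\nu2\,ds,\qquad\Box Z=\tfrac\nu2Z,\qquad\Box\nu=2|Z_s|^2-\nu(1-\nu).
\end{equation}
In particular $\Box\nu\ge-\nu$, so $\nu\ge0$ by (\ref{MP}). Since $Z$ is not constant, the strong maximum principle gives $\nu>0$.

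Put $n=\sqrt\nu$ and $Y=(Z,n)$. This is a curve in the open upper unit hemisphere, running from $(-1,0,0)$ to $(1,0,0)$. Put
\[
w=|Y_s|^2,\qquad Q=w-\tfrac\nu2,\qquad q=n_s/n.
\]
The function $Q$ is bounded, since $\nu_s^2\le2\nu\sup|\nu_{ss}|$. By (\ref{Zeq}), $\Box Y=\frac\nu2Y+\frac Qn(0,0,1)$. Using $[\partial_\tau,\partial_s]=\frac\nu2\partial_s$ and $|Y|=1$, we find
\begin{align*}
\Box w&=2\nu w-2|Y_{ss}|^2+2n_s(Q/n)_s\\
&=2\nu w-2|Y_{ss}|^2+2qw_s-2q^2w-n_s^2,\\
\Box\tfrac\nu2&=Q+\tfrac12\nu^2-n_s^2,\\
|Y_{ss}+wY-qY_s|^2&=|Y_{ss}|^2-w^2-qw_s+q^2w.
\end{align*}
Therefore
\begin{equation}\label{Q}
\Box Q=-Q-2Q^2-2\,|Y_{ss}+wY-qY_s|^2.
\end{equation}
By (\ref{MP}), $Q\le0$. That is, $|Y_s|\le n/\sqrt2$.

Next we show that $\nu$ decays. We have $|\nu_s|\le\sqrt2\,\nu$, and $u_{ss}^2\le CB$ by interpolation. Since $Z_1Z_{1,s}=-\frac12\nu_s-Z_2Z_{2,s}$, it follows that $|Z_s|^2\le C(\nu^2+B)$ for large $|r|$. There $\nu$ is small, so $\Box\nu\le-\frac\nu2+CB$. After enlarging $C$ this holds everywhere. Applying (\ref{MP}) to $\nu-2CB$ gives $\nu\le2CB$.

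So $I=\int n\,ds$ is finite, and is continuous on $\mathcal S$. Moreover
\[
I'=\int\frac Qn\,ds\le0,\qquad I\ge\sqrt2\,\mathrm{length}(Y)\ge\sqrt2\,\pi.
\]
Take an element of $\mathcal S$ that maximizes $I(0)$. For it, $I$ is constant for $\tau\le0$, so $Q=0$ there. By (\ref{Q}), $Y$ traces half of a great circle, and $I=\sqrt2\,\pi$. Hence equality holds in the last display for every element of $\mathcal S$. Thus for some $|\alpha|<\frac\pi2$,
\[
Y=(\sin\varphi,\ \sin\alpha\cos\varphi,\ \cos\alpha\cos\varphi),\qquad\varphi_s=\frac{\cos\alpha\cos\varphi}{\sqrt2},\qquad|\varphi|<\frac\pi2.
\]
It follows that $du/d\varphi=\tan\alpha$, so that $J_e=\pi|\tan\alpha|$. Also $da/d\varphi=\tan\varphi/\cos\alpha$. So the measure $dz$, which is proportional to $e^{-a}ds$, is proportional to $(\cos\varphi)^{\sec\alpha-1}d\varphi$. The average of $u_s^2=\frac12\sin^2\alpha\cos^2\varphi$ for this measure is
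\[
\frac{\sin^2\alpha}2\cdot\frac{\sec\alpha}{\sec\alpha+1}=\frac{1-\cos\alpha}2.
\]
Finally, we can pass to the limit in (\ref{gard}), because the integrand is bounded and $dz/m=\sech(r/\sqrt2)\,dr/(\sqrt2\pi)$. This proves the proposition.
\end{proof}

\subsection{Small jumps}\label{ss34}

\begin{prop}\label{slow}
Let $e=vw$. Consider a sequence of solutions that are pinched on $[\theta\tau_i,\tau_i]$, where $\theta<1$ is fixed and $\tau_i\to\infty$. Suppose that $|u_v-b|+|u_w-b|\le C\tau^{-1/2}$ there, for a constant $b$, and that $\log\ell_e(\tau_i)=o(\tau_i)$. Then at time $\tau_i$,
\[
\tau(\log\ell_e)'=-\frac{\tau(u_v-u_w)^2}{4\pi^2}+o(1).
\]
Moreover, on the collar $u$ lies between $u_v$ and $u_w$ up to $o(\tau_i^{-1/2})$.
\end{prop}
\begin{proof}
Choose $\Theta_i$ with $|\log\ell_e(\tau_i)|=o(\Theta_i)$ and $\Theta_i=o(\tau_i)$. As $\ell_e\le C/\tau$, we also have $\log\tau_i=o(\Theta_i)$. By Proposition \ref{flux}, $u_v$ and $u_w$ vary by $o(\tau_i^{-1/2})$ on $[\tau_i-10\Theta_i,\tau_i]$. Apply Lemma \ref{mp} on the whole collar, with $\tau_0=\tau_i-10\Theta_i$ and with the midpoint of $u_v(\tau_i)$ and $u_w(\tau_i)$ as the constant. This proves the last assertion at all times in $[\tau_i-\Theta_i,\tau_i]$.

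So $U_i=\sqrt{\tau_i}\,(u-b)$ is bounded on the collar during that interval. By (\ref{osc}) it is also bounded on the adjacent thick regions. Parabolic estimates bound its derivatives on the collar at times near $\tau_i$. Pass to a limit based on the geodesic $e$. By Lemma \ref{liou} it is the static hyperbolic plane, and $U_i$ converges to a bounded ancient solution $U$ of the heat equation.

Let $U_\pm$ be the limits of $U_i(\cdot,\tau_i)$ at the two base points $p_v,p_w$. Lemma \ref{mp} on the half collars, with $\tau_0=\tau_i-\Theta_i$, gives $|U-U_\pm|\le CB_0$ for $\pm r\ge0$, where $B_0=\sech^\epsilon(r/\sqrt2)$. The harmonic function $U_0$ that is affine in $z/m$ and has end values $U_\pm$ obeys the same bounds. Since $\Delta B_0\le-cB_0$, we get $|U-U_0|\le Ce^{-c(\tau-\tau_0)}B_0$ for every $\tau_0\le\tau$. Hence $U=U_0$. By (\ref{cyl}),
\[
|\nabla U_0|=\frac{|U_+-U_-|}{\sqrt2\pi}\sin\frac{\pi z}m.
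\]
So the contribution of the collar to $\tau_i$ times (\ref{gard}) tends to $-(U_+-U_-)^2/4\pi^2$.

It remains to treat the ends of $\cA$. Recall that $\tau/m_e\le C$. The region $\{z\le\eta\}$ contributes at most $C\eta$. The region $\{\eta\le z\le z_0\}$ lies within a bounded distance of the collar boundary, so it contributes $o(1)$ by (\ref{thick}). The other end is the same. Since $\eta$ is arbitrary, this proves the proposition.
\end{proof}

\section{Dynamics on the dual graph}\label{s4}

In Subsection \ref{ss41} we derive the ODE that governs the slow edges. The remaining subsections prove Theorem \ref{main}, Theorem \ref{real} and Corollary \ref{tri}.

\subsection{The limiting ODE}\label{ss41}

Fix $\Gamma$ and numbers $b_v$, and orient the slow edges arbitrarily. Consider controlled solutions that are pinched along $\Gamma$ at some large time. For later times put
\[
\sigma=\log\tau,\qquad x_e=\frac\tau{4\pi m_e},\qquad y_v=\frac{\sqrt\tau\,(u_v-b_v)}{2\pi},\qquad\xi=(x,y).
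\]
A bound on $x$ at a given time means that the solution is pinched at that time. On the set where $x\ge0$ and $x_e=0$ for all fast $e$, consider the system
\begin{equation}\label{ode}
\frac{dx_e}{d\sigma}=x_e\big(1-j_e(y)^2\big),\qquad A_v\frac{dy_v}{d\sigma}=\frac{A_v}2y_v-\sum_{e=vw}x_e(y_v-y_w).
\end{equation}
In this and the following formulas, only slow edges appear.

\begin{prop}\label{shadow}
Suppose that $\sigma_i\to\infty$ and $\xi_i(\sigma_i)\to\xi$ for a sequence of solutions. Then $\xi_i(\sigma_i+\cdot)$ converges uniformly on $[0,1]$ to the solution of (\ref{ode}) that starts at $\xi$.
\end{prop}
\begin{proof}
The solutions remain pinched on these intervals. By Lemma \ref{len} and (\ref{dec}), the $x_e$ are uniformly Lipschitz in $\sigma$. By Proposition \ref{flux}, the $y_v$ are uniformly Lipschitz up to an error $o(1)$. So a subsequence converges uniformly.

On a fast edge $|u_v-u_w|\ge c$, so $\ell_e\le C\tau^{-2}$ and $x_e\to0$. The second equation is now the limit of (\ref{fl}). For a slow edge, Proposition \ref{slow} gives the first equation on the open set where the limit of $x_e$ is positive. A positive solution of that equation cannot reach zero, so the equation holds everywhere. The limit is unique, and the proposition follows.
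\end{proof}

Put
\[
\cL(x,y)=\frac12\sum_ex_e\big(j_e(y)^2-1\big)-\frac14|y|^2.
\]
Along (\ref{ode}),
\[
\frac{d\cL}{d\sigma}=-\Big|\frac{dy}{d\sigma}\Big|^2-\frac12\sum_ex_e\big(j_e(y)^2-1\big)^2,
\]
which vanishes only at equilibria. At an equilibrium, $j_e(y)=\pm1$ whenever $x_e>0$. Summing the second equation over a component of the subgraph formed by all the vertices and these edges shows that $\sum A_vy_v=0$ on that component. So \emph{only finitely many $y$ occur at equilibria}, and they are rational. At an equilibrium we also have $\cL=-\frac14|y|^2$ and $\sum x_e=\frac12|y|^2$. Thus the equilibria form a compact set, on which $\cL$ takes finitely many values. We write $\cL(\sigma)$ for $\cL(\xi(\sigma))$.

\begin{lem}\label{mono}
If $\xi$ stays in a fixed bounded set on $[\sigma_1,\sigma_2]$, then $\cL(\sigma_2)\le\cL(\sigma_1)+o(1)$ as $\sigma_1\to\infty$, uniformly in $\sigma_2$ and in the solution.
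\end{lem}
\begin{proof}
If not, there is a sequence of solutions for which $\cL$ crosses upward, at times tending to infinity, a fixed interval $[c_1,c_2]$ containing no equilibrium value. Let $\sigma'$ be the last time at which $\cL=c_1$ before $\cL$ first reaches $c_2$. By Proposition \ref{shadow}, along a subsequence $\cL<c_2$ on $[\sigma',\sigma'+1]$ and $\cL(\sigma'+1)<c_1$. This contradicts the choice of $\sigma'$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Fix a flow, and take $\Gamma$ and $b_v$ from Proposition \ref{Gam} and (\ref{bv}). Part (i) has been proved. The curve $\xi(\sigma)$ is bounded, so $\cL(\sigma)$ converges by Lemma \ref{mono}. By Proposition \ref{shadow}, every accumulation point of $\xi$ is an equilibrium. As $y$ is continuous and has finitely many possible accumulation points, it converges to some $y^*$.

Let $e$ be slow. Proposition \ref{fast} gives $\log\ell_e=o(\tau)$. So Proposition \ref{slow} applies, and
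\[
\ell_e=\tau^{-j_e(y^*)^2+o(1)}.
\]
Since $\ell_e\le C/\tau$, we have $|j_e(y^*)|\ge1$. Orient $e$ so that $j_e(y^*)\ge1$. There is then no directed cycle. With this orientation, the equilibrium equations for a point $(x^*,y^*)$ read
\begin{equation}\label{KKT}
x^*_e\ge0,\qquad x_e^*\big(j_e(y^*)-1\big)=0,\qquad\frac{A_v}2y_v^*=\sum_ex_e^*\frac{\partial j_e}{\partial y_v}.
\end{equation}
These are the Lagrange multiplier conditions for the convex problem (\ref{QP}). Hence $y^*$ is its solution, which proves (ii). Finally, $L_e(t)$ is comparable to $\sqrt t\,\ell_e$. So (iii) follows from the formula above and Proposition \ref{fast}. \qed

\subsection{Proof of Theorem \ref{real}}

Fix an asymptotic datum. If $\Gamma=\emptyset$, a product flow will do, so assume that $\Gamma\ne\emptyset$. Let $y^*$ solve (\ref{QP}) and choose $x^*$ satisfying (\ref{KKT}). Put $\cL^*=-\frac14|y^*|^2$. Since $j_e(y^*)\ge1$,
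\begin{equation}\label{up}
\cL(x,y^*)\ge\cL^*\qquad\text{for all }x\ge0.
\end{equation}
For a small vector $\zeta=(\zeta_v)$, put $x_e(\zeta)=x_e^*\big(2-j_e(y^*+\zeta)^2\big)\ge0$. By (\ref{KKT}),
\begin{equation}\label{down}
\begin{split}
\cL(x(\zeta),y^*+\zeta)&=\cL^*-\frac{|\zeta|^2}4+\frac12\sum_ex_e^*\,j_e(\zeta)^2\Big(1-\big(2+j_e(\zeta)\big)^2\Big)\\
&\le\cL^*-\frac{|\zeta|^2}4.
\end{split}
\end{equation}
Fix $r_0>0$ so small that this holds for $|\zeta|\le r_0$, and that $y^*$ is the only $y$ occurring at an equilibrium with $|y-y^*|\le2r_0$.

Extend $\Gamma$ to a pants decomposition. Let $F$ be the vector of Fenchel--Nielsen coordinates (logarithms of lengths, and twists) of the added curves, and let $F^*$ be its value for the metrics $\gamma_v$.

\subsubsection{Initial data}

Let $T$ be large and put $\sigma_0=\log T$. The parameters are $(\zeta,\zeta')$ with $|\zeta|,|\zeta'|\le r_0$. Choose hyperbolic metrics $\gamma$ on $M$, continuously in the parameters, with $F=F^*+\zeta'$ and with zero twists along $\Gamma$. For the lengths, take $\ell_e=e^{-T}$ if $e$ is fast, and $T/(4\pi m_e)=x_e(\zeta)+T^{-1}$ if $e$ is slow.

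Let $u$ equal $b_v+2\pi(y_v^*+\zeta_v)/\sqrt T$ on $M_v$, except in bands around the geodesics of $\Gamma$. The band is $\{|r|\le1\}$ for a slow edge and $\{|r|\le\sqrt T\}$ for a fast edge. Interpolate across it with a fixed cutoff function of $r$ or $r/\sqrt T$, respectively. Then $|\nabla^ku|\le C_kT^{-1/2}$ for $k\ge1$, and $E\le CT^{-2}$. Choose points $p_v$ on the collar boundaries, continuously in the parameters.

Let $\phi$ solve
\[
2\Delta_\gamma\phi=e^{2\phi}-1-|\nabla u|_\gamma^2.
\]
Constant sub- and supersolutions give a solution with $0\le\phi\le C/T$. It is unique, depends continuously on the parameters, and has bounded derivatives. The metric $g=e^{2\phi}\gamma$ has $P=0$, and so $W=E\le CT^{-2}$.

Run (\ref{nf}) from these data at time $T$. The solution exists for all time by \cite[Theorem 1.1(ii)]{LS}. On a time interval of definite length, (\ref{B}) holds and $R\le-\frac12$, so that $e^{2\Phi}\le2$. By Proposition \ref{ctrl}(b), for large $T$ these solutions are controlled, uniformly in $T$ and in the parameters. They are pinched along $\Gamma$ at time $T$, and
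\begin{equation}\label{init}
y(\sigma_0)=y^*+\zeta,\qquad\cL(\sigma_0)\le\cL^*-\tfrac14|\zeta|^2+o(1).
\end{equation}

If a solution is pinched at time $\tau_1$, with $F(\tau_1)$ in a fixed bounded set, then
\begin{equation}\label{F}
\sup_{\tau_2\ge\tau_1}|F(\tau_2)-F(\tau_1)|=o(1)\qquad\text{as }\tau_1\to\infty.
\end{equation}
Indeed, by (\ref{thick}), along any sequence the hyperbolic metrics at times $\tau_1$ and $\tau_2$ subconverge to the same marked cusped surfaces, and $F$ is continuous under such convergence.

\subsubsection{Linking}

Put $\cN=\{|y-y^*|\le2r_0,\ |x|\le C_0\}$. Here $C_0$ is so large that all initial values of $x$, and all equilibria, have $|x|<C_0$. No equilibrium lies on the boundary of $\cN$. By Proposition \ref{shadow} and compactness, there is a $c_0\in(0,r_0^2/8)$ such that for large $T$, if $\xi(\sigma)$ lies on that boundary then $\cL(\sigma+1)\le\cL(\sigma)-2c_0$. At the first such time, $\cL\le\cL^*+o(1)$ by (\ref{init}) and Lemma \ref{mono}. Hence the following holds for large $T$.
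\begin{itemize}
\item[$(*)$] If $\cL\ge\cL^*-c_0$ on $[\sigma_0,\sigma]$, then $\xi\in\cN$ on $[\sigma_0,\sigma-1]$, and $\xi$ lies in a fixed bounded set on $[\sigma_0,\sigma]$.
\end{itemize}
We now fix a sufficiently large $T$.

Let $f:\R\to[0,1]$ be continuous, equal to $0$ below $\cL^*-c_0$ and to $1$ above $\cL^*-c_0/2$. Given $\sigma_1>\sigma_0$, define the stopping time
\[
\widehat\sigma=\sigma_0+\int_{\sigma_0}^{\sigma_1}f\Big(\min_{[\sigma_0,\sigma]}\cL\Big)\,d\sigma.
\]
It is continuous in the parameters. Either $\widehat\sigma=\sigma_0$, or $\cL\ge\cL^*-c_0$ on $[\sigma_0,\widehat\sigma]$. Consider the map
\[
(\zeta,\zeta')\longmapsto\big(y(\widehat\sigma)-y^*,\ F(\widehat\sigma)-F^*\big).
\]
When $|\zeta|=r_0$, (\ref{init}) gives $\widehat\sigma=\sigma_0$, so the first component is $\zeta$. By (\ref{F}), the second component is always within $r_0/2$ of $\zeta'$. So the linear homotopy to the identity has no zero on the boundary of the parameter domain. By degree theory, the map has a zero.

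At this zero, $\cL(\widehat\sigma)\ge\cL^*$ by (\ref{up}). By $(*)$ and Lemma \ref{mono}, $\cL>\cL^*-c_0/2$ on $[\sigma_0,\widehat\sigma]$. This forces $\widehat\sigma=\sigma_1$. We have found a solution with $\xi\in\cN$ on $[\sigma_0,\sigma_1-1]$ and $F(\sigma_1)=F^*$.

Let $\sigma_1\to\infty$ and take a limit of the parameters. The resulting solution stays in $\cN$ forever. So it is pinched along $\Gamma$ at all times, and $u_v\to b_v$. Applying (\ref{F}) to the approximating solutions shows that $F\to F^*$. The limit of $y$ occurs at an equilibrium in $\cN$, so it is $y^*$, and the slow edges have the prescribed orientation. Translating the initial time to $t=0$ does not affect the asymptotics. This proves Theorem \ref{real}. \qed

\subsection{Proof of Corollary \ref{tri}}

The three types are exhaustive and mutually exclusive. Types (II) and (III) occur by Theorem \ref{real}, with $\Gamma$ a single separating curve.

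In type (I), the geometry of $M$ is uniformly bounded, so $D\ge cE$ by the Poincar\'e inequality. Then $E$ and $W$ decay exponentially in $\tau$, and interpolation gives the stated convergence.

In type (II), the formula for $\osc u$ follows from (\ref{osc}), Theorem \ref{main}(ii) and the last assertion of Proposition \ref{slow}. In particular all limits have constant $u$. Lemma \ref{liou} then gives the uniform convergence of the curvature and of $\nabla u$.

By (\ref{cyl}), the collar of $e$ has $\gamma$-length $2\sqrt2\log(1/\ell_e)+O(1)$. Its circles, and the components of the complement of the collars, have bounded diameter. By Lemma \ref{far} and the bound on $\phi$, the $g$-length of the collar is $(2\sqrt2+o(1))\log(1/\ell_e)$. The fibers of $N\to M$ have bounded length. The Gromov--Hausdorff limits, and hence the asymptotics of the diameter, now follow from Theorem \ref{main}(iii).

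It remains to prove openness. Given a flow and a large $T$, all flows with sufficiently close initial data satisfy the hypotheses of Proposition \ref{ctrl}(b) at time $T$, with constants independent of $T$. So they satisfy (\ref{dec}) uniformly. By Lemma \ref{len}, the minimum of $\ell_0$ and the length of the shortest closed $\gamma$-geodesic changes by $O(1/T)$ after time $T$. Its limit is positive exactly in type (I). By (\ref{ev}), the quantity $\inf_b\int(u-b)^2dV$ also changes by $O(1/T)$. Its limit is positive exactly in type (III). Taking $T$ large shows that both types are open. \qed

\end{document}
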